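# Two quantum rounds versus $n^{1/3}$ classical rounds for a locally checkable problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a locally checkable labeling problem on bounded-degree graphs, with no input labels and one output bit per node, that a distributed quantum algorithm solves with certainty in two rounds. Every classical algorithm needs $\Omega(n^{1/3})$ rounds, even with shared randomness, and this bound is tight up to polylogarithmic factors. The largest quantum speedup previously known for such a problem was a factor of $(\log\log n)^{0.99}$. This answers the question of Balliu et al. (SODA 2026) of whether the speedup can exceed doubly logarithmic factors.

## 1. Introduction

In the LOCAL model, the $n$ nodes of a graph have unique identifiers and exchange unbounded messages with their neighbours in synchronous rounds. In quantum-LOCAL they may also process and send qubits, starting without entanglement. A *locally checkable labeling problem* (LCL) [16] asks for a labeling of a bounded-degree graph from a finite alphabet, subject to constraints on balls of constant radius. How much can quantum communication speed up an LCL?

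### Previous results

| Source | Quantum rounds | Classical rounds | A fixed LCL? |
|---|---|---|---|
| Le Gall, Nishimura, Rosmanis [14] | $O(1)$ | $\Omega(n)$ | no, the constraint is global |
| Balliu et al. [1] | $1$ | $\Omega(\Delta)$ | no, the degree $\Delta$ must grow |
| Balliu et al. [2] | $O(\log n)$ | $\Omega(\log n\,(\log\log n)^{0.99})$ | yes |
| Flin, Li, Suomela [9] | $O(1)$ | $\Theta(\log^* n)$ | yes |
| **This paper** | $2$ | $\tilde\Theta(n^{1/3})$ | yes |

There are also limits on the speedup. An LCL solvable in $T$ quantum rounds is solvable in $\tilde O(\sqrt{nT})$ classical rounds [2]. On trees, $n^{o(1)}$ quantum rounds imply $O(\log n)$ classical rounds [8].

The main open question of [2] is: "can we construct LCLs where quantum-LOCAL helps more than some doubly-logarithmic factors?" We show that it can help by a polynomial factor.

### The result

Call a set $Z$ of nodes *even* if every node of the graph has an even number of neighbours in $Z$. Let $q(Z)$ be the number of edges inside $Z$, modulo 2.

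> **Local Parity.** Output a bit $y_v$ at each node $v$ so that
> $$\sum_{v\in Z}y_v=q(Z)\pmod 2$$
> for every even set $Z$ with $|Z|\le 48$.

**Theorem 1.** Fix $\Delta\ge 263$. On graphs of maximum degree at most $\Delta$, Local Parity is an LCL with the following properties.

**(a)** A quantum algorithm solves it on every graph in two rounds with probability 1. Each message is one qubit. The algorithm needs neither identifiers nor knowledge of $n$.

**(b)** Every classical randomized algorithm using at most $(n/24)^{1/3}-4$ rounds fails with probability at least $1/27$ on some $n$-node graph. This holds even with shared randomness.

**(c)** A deterministic classical algorithm solves it in $\tilde O(n^{1/3})$ rounds.

Parts (b) and (c) are the new results. Part (a) is the standard measurement of a graph state.

Without the bound on $|Z|$, the task is a case of the hidden linear function problem of Bravyi, Gosset and König [4]. The lower bounds for graph-state problems in [3, 4, 14] use parity constraints along long cycles, which cannot be checked locally. Our main step is to construct graphs in which constraints of constant size already force nonclassical correlations at long range.

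## 2. The idea: a quantum point with no classical counterpart

Our construction has a parallel in the theory of quantum suplattices of Jenča and Lindenhovius [12], which builds on Kornell's quantum sets [13]: *the quantum power set of an ordinary set is larger than its ordinary power set*. For a set $I$, its atoms are the irreducible finite-dimensional families of projections $(p_i)_{i\in I}$. Ordinary subsets are just the one-dimensional atoms. In [12], the extra atoms explain why a complete lattice can fail to be a quantum suplattice.

A deterministic algorithm with binary outputs is a subset of the set of local views, hence a one-dimensional atom. The parity constraints below exclude every one-dimensional atom but admit a higher-dimensional one. Our network encodes the multiplication table of that atom.

All arithmetic on bits and vectors below is over $\mathbb F_2$. Let $H=\mathbb F_2^2$ and $H^\times=H\setminus\{0\}$, and put
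$$s(u,v)=u_1v_2,\qquad \omega(u,v)=s(u,v)+s(v,u),\qquad \theta(u)=s(u,u).$$
Then $\omega(u,u)=0$. The three elements of $H^\times$ sum to zero, and exactly one of them has $\theta=1$.

The *magic cube* has unknown bits $f_i(a)$, for $i\in\{1,2,3\}$ and $a=(a_1,a_2,a_3)\in(H^\times)^3$. Its equations are
$$f_1(a)+f_2(a)+f_3(a)=\theta(a_1)\theta(a_2)\theta(a_3)\quad\text{for every }a, \tag{1}$$
$$\sum_{a_i\in H^\times}f_i(a)=0\quad\text{for every } i \text{ and every choice of the other two coordinates.} \tag{2}$$

**Lemma 2.** The magic cube has no solution in bits.

*Proof.* Sum (1) over all 27 triples. The left side is 0 by (2), and the right side is 1. ∎

The magic cube does have a quantum solution. Let $B=s\otimes\omega$ on $H\otimes H$. Since $B+B^{\mathsf T}=\omega\otimes\omega$ is nondegenerate, there is an irreducible family of $4\times4$ unitaries with
$$M(u)M(v)=(-1)^{B(u,v)}M(u+v).$$
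The nine operators $M(b\otimes c)$, for $b,c\in H^\times$, form the Mermin–Peres square [15, 17]. Replace $(-1)^{f_1(a)},(-1)^{f_2(a)},(-1)^{f_3(a)}$ by
$$I,\qquad M(a_2\otimes a_3)^{\theta(a_1)},\qquad \big((-1)^{\theta(a_2)\theta(a_3)}M(a_2\otimes a_3)\big)^{\theta(a_1)}.$$
These observables commute within each equation and satisfy (1) and (2) multiplicatively. Their spectral projections form the required four-dimensional atom.

In Section 4 we place this atom's sign table $\theta(a_1)B$ on one face of a large cube. Local parity constraints will come from invariance under local gauge transformations. Noncommutativity of the atom breaks that invariance on the face, and a term in the interior of the cube restores it.

This cancellation is a discrete form of anomaly inflow [6], and the formulas are cubical versions of the cup and cup-1 products. The interior term has the type of the three-dimensional cluster state [18]. That state was combined with the magic square in [5] for a different purpose, tolerance to noise.

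## 3. Local checkability and the quantum algorithm

Let $G=(V,E)$ have adjacency matrix $A$, and identify subsets of $V$ with vectors in $\mathbb F_2^V$. A vector $z$ is even exactly when $Az=0$. The form $q(\beta)=\sum_{uv\in E}\beta_u\beta_v$ satisfies
$$q(\beta+z)=q(\beta)+q(z)+\beta\cdot Az. \tag{3}$$
In particular, $q$ is linear on the space of even sets.

**Local checkability.** Let $Z$ be even with $|Z|\le48$. Split $Z$ into components by joining nodes at distance at most 2 in $G$. No node has neighbours in two components, so each component is even. Each has diameter at most $\rho:=94$ in $G$, and the equation for $Z$ is the sum of their equations.

It therefore suffices to check even sets of size at most 48 and diameter at most $\rho$. We call these sets *tests*. They can be recognized and checked within radius $\rho+1$, so Local Parity is an LCL.

**Graph states.** Write $\mathsf X,\mathsf Z$ for the Pauli operators, and put
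$$\Psi=2^{-n/2}\sum_\beta(-1)^{q(\beta)}|\beta\rangle,\qquad g(w)=\mathsf X^w\mathsf Z^{Aw}\quad(w\in\mathbb F_2^V).$$
By (3),
$$g(w)\Psi=(-1)^{q(w)}\Psi. \tag{4}$$

**Proof of Theorem 1(a).** Each node $v$ does the following.

1. Prepare $(|0\cdots0\rangle+|1\cdots1\rangle)/\sqrt2$ on $\deg(v)+1$ qubits. Keep one and send one to each neighbour.
2. Apply $\operatorname{diag}(1,1,1,i)$ to the kept qubit and each received qubit in turn. Send the received qubits back.
3. Reset the returned qubits by CNOT gates from the kept qubit.

On the basis state $\beta$, each edge $uv$ contributes the phase $i^{\beta_u\beta_v}$ twice. The kept qubits are therefore in the state $\Psi$. Each node measures $\mathsf X$, obtains $(-1)^{y_v}$, and outputs $y_v$. For even $z$ we have $g(z)=\mathsf X^z$, so (4) gives $y\cdot z=q(z)$ with certainty. ∎

## 4. A gauge-invariant quadratic form

Fix $a\in(H^\times)^3$ and an integer $L\ge3$. Divide $[0,L]^3$ into unit cubes, and let $F_i$ be the face $\{x_i=0\}$. We use *vertex* and *lattice edge* for this complex, and *node* for the network constructed later. Orient lattice edges in the increasing direction.

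### Coefficient spaces

Let $W=H\otimes H\otimes H$. For each cell $\sigma$ of the complex, define
$$W_\sigma=H_1\otimes H_2\otimes H_3,\qquad H_i=\begin{cases}\langle a_i\rangle&\text{if }\sigma\subset F_i,\\ H&\text{otherwise.}\end{cases}$$
If $\tau$ is a face of $\sigma$, then $W_\tau\subseteq W_\sigma$.

A *field* $\beta$ assigns a vector $\beta(e)\in W_e$ to each lattice edge. For a unit square $p$, let $\varphi(p)\in W_p$ be the sum of $\beta$ over its four edges.

A *gauge* $\lambda$ assigns a vector $\lambda(x)\in W_x$ to each vertex, with $\lambda(x)=0$ whenever some coordinate of $x$ equals $L$. It defines the field $\delta\lambda(x,x')=\lambda(x)+\lambda(x')$. Replacing $\beta$ by $\beta+\delta\lambda$ leaves $\varphi$ unchanged.

Define forms on $W$, none of which depends on $a$:
$$B_3=s\otimes\omega\otimes\omega,\qquad B_2=s\otimes s\otimes\omega,\qquad Q(u)=(s\otimes s\otimes s)(u,u).$$
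For $u,v\in W_\sigma$ they satisfy the following identities.

- **(I1)** If $\sigma\subset F_2$ or $\sigma\subset F_3$, then $B_3(u,v)=0$.
- **(I2)** If $\sigma\subset F_3$, then $B_2(u,v)=0$.
- **(I3)** If $\sigma\subset F_1$, then $B_2(u,v)+B_2(v,u)=B_3(u,v)$.
- **(I4)** If $\sigma\subset F_1\cap F_2$, then $Q(u+v)+Q(u)+Q(v)=B_2(u,v)$.

Both sides of each identity are bilinear, so it suffices to check pure tensors. The first two follow from $\omega(a_i,a_i)=0$. The last two follow from $s+s^{\mathsf T}=\omega$ and the symmetry of $\omega$.

### The form

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the unit vectors. Let $p_i(x)$ be the unit square perpendicular to $\epsilon_i$ with lowest corner $x$.

For a square $p$, write $p^-$ and $p^+$ for its lowest and highest corners. If $p\subset F_1$, let $(e_1,e_2)$ and $(e_3,e_4)$ be the two increasing paths from $p^-$ to $p^+$, with $e_1$ parallel to $\epsilon_2$.

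Define $\Phi_a=\Phi^{\rm bulk}+\Phi^{\rm face}+\Phi^{\rm axis}$ by
$$\Phi^{\rm bulk}(\beta)=\sum_{x\in\{0,\dots,L-1\}^3}\ \sum_{i=1}^3B_3\big(\beta(x,x+\epsilon_i),\ \varphi(p_i(x+\epsilon_i))\big),$$
$$\Phi^{\rm face}(\beta)=\sum_{p\subset F_1}\Big[B_2(\beta(e_1),\beta(e_2))+B_2(\beta(e_3),\beta(e_4))+B_2\big(\varphi(p),\beta(e_1)+\beta(e_2)\big)\Big],$$
$$\Phi^{\rm axis}(\beta)=\sum_{e\subset F_1\cap F_2}Q(\beta(e)).$$

**Lemma 3.** For every field $\beta$ and every gauge $\lambda$,
$$\Phi_a(\beta+\delta\lambda)=\Phi_a(\beta)+Q(\lambda(0)).$$

*Proof.* We compute the change in each of the three terms.

**Bulk.** The change for the unit cube with lowest corner $x$ is
$$\sum_iB_3\big(\lambda(x)+\lambda(x+\epsilon_i),\ \varphi(p_i(x+\epsilon_i))\big).$$
The values of $\varphi$ on the six faces of a unit cube sum to zero. Hence $\sum_i\varphi(p_i(x+\epsilon_i))=\sum_i\varphi(p_i(x))$. The change is therefore the sum of $B_3(\lambda(p^-),\varphi(p))$ over those six faces.

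When we sum over all unit cubes, interior squares cancel. Squares in a plane $x_i=L$ contribute zero because $\lambda$ vanishes there. Squares in $F_2$ or $F_3$ contribute zero by (I1). So $\Phi^{\rm bulk}$ changes by
$$\sum_{p\subset F_1}B_3(\lambda(p^-),\varphi(p)). \tag{5}$$

**Face.** For an oriented lattice edge $e=(x,x')$ in $F_1$, put
$$h(e)=B_2(\lambda(x),\beta(e))+B_2(\beta(e),\lambda(x'))+B_2\big(\lambda(x),\lambda(x)+\lambda(x')\big).$$
Consider an increasing path $(e,e')$ with field values $b,b'$ and successive gauge values $u,m,v$. Expanding by bilinearity gives
$$\begin{aligned}&B_2(b+u+m,\ b'+m+v)+B_2(b,b')\\&\qquad=h(e)+h(e')+B_2(u,b+b')+B_2(b+b',v)+B_2(u,u+v).\end{aligned}$$
Add this identity for the two paths around a square $p$, with $u=\lambda(p^-)$ and $v=\lambda(p^+)$. The first two summands for $p$ change by
$$\sum_{e\subset p}h(e)+B_2(u,\varphi(p))+B_2(\varphi(p),v).$$
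The third summand changes by $B_2(\varphi(p),u+v)$. By (I3), the total change for $p$ is
$$\sum_{e\subset p}h(e)+B_3(\lambda(p^-),\varphi(p)).$$

Now sum over $p\subset F_1$. Interior lattice edges cancel. On the sides $x_2=L$ and $x_3=L$ we have $h=0$ because $\lambda=0$. On the side $F_1\cap F_3$ we have $h=0$ by (I2). So $\Phi^{\rm face}$ changes by
$$\sum_{p\subset F_1}B_3(\lambda(p^-),\varphi(p))+\sum_{e\subset F_1\cap F_2}h(e). \tag{6}$$

**Axis.** Let $e\subset F_1\cap F_2$ have field value $b$ and gauge values $u,v$ at its ends. By (I4), $B_2$ is symmetric and alternating on $W_e$. Hence $h(e)=B_2(b,u+v)+B_2(u,v)$. Applying (I4) twice gives
$$Q(b+u+v)+Q(b)=h(e)+Q(u)+Q(v).$$
The last two terms telescope along the axis, and $\lambda(0,0,L)=0$. So $\Phi^{\rm axis}$ changes by
$$\sum_{e\subset F_1\cap F_2}h(e)+Q(\lambda(0)). \tag{7}$$

The sum of (5), (6) and (7) is $Q(\lambda(0))$. ∎

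## 5. The classical lower bound

### The 27 graphs

Give each $W_e$ its tensor-product basis, using the standard basis for a factor $H$ and the basis $\{a_i\}$ for a factor $\langle a_i\rangle$. Let
$$V=\{(e,k): e\text{ a lattice edge},\ 1\le k\le\dim W_e\}.$$
This set does not depend on $a$, and $|V|\le 24(L+1)^3$. The bases identify fields with vectors in $\mathbb F_2^V$.

Expand $\Phi_a$ in these coordinates, using $t^2=t$. There are a unique simple graph $G_a$ on $V$ and a unique vector $\ell_a$ such that
$$\Phi_a(\beta)=q_{G_a}(\beta)+\ell_a\cdot\beta.$$
Two properties follow from the definition of $\Phi_a$.

**(G1)** Nodes $(e,k)$ and $(e',k')$ can be adjacent only if $e$ and $e'$ lie in a common unit cube. The unit cubes containing $e$ have at most 33 lattice edges in total. So $G_a$ has maximum degree at most $8\cdot33-1=263$.

**(G2)** The coefficient of a monomial depends on $a$ only through the basis vectors of its variables. Changing $a_i$ can therefore change only graph edges incident to, and entries of $\ell_a$ at, nodes $(e,k)$ with $e\subset F_i$.

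### Local constraints imply equation (1)

Let $y$ be a valid output on $G_a$, and let $\lambda$ be a gauge supported at one vertex. The vector $z=\delta\lambda$ has at most $6\cdot8=48$ nonzero coordinates. By (3) and Lemma 3,
$$\beta\cdot Az+q(z)+\ell_a\cdot z=Q(\lambda(0))\qquad\text{for all }\beta.$$
It follows that $Az=0$ and $q(z)=\ell_a\cdot z+Q(\lambda(0))$. Thus $z$ is an even set of size at most 48, and validity of $y$ gives
$$(y+\ell_a)\cdot\delta\lambda=Q(\lambda(0)). \tag{8}$$

The vector $w=a_1\otimes a_2\otimes a_3$ lies in every $W_x$, and $Q(w)=\theta(a_1)\theta(a_2)\theta(a_3)$. For each $x\in\{0,\dots,L-1\}^3$, apply (8) to the gauge with value $w$ at $x$ and zero elsewhere. Add these equations.

On the right, only $x=0$ contributes. On the left, lattice edges with both ends in $\{0,\dots,L-1\}^3$ cancel. The remaining ones form three sets $E_1,E_2,E_3$, where $E_i$ consists of the lattice edges from $x_i=L-1$ to $x_i=L$ whose other coordinates are at most $L-1$.

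Let $w_{e,k}$ be the $k$th coordinate of $w$ in the basis of $W_e$. For any output $y$ on $G_a$, valid or not, define
$$f_i(a)=\sum_{e\in E_i}\sum_k(y+\ell_a)_{(e,k)}\,w_{e,k}. \tag{9}$$
We have shown that **if $y$ is valid on $G_a$, then (1) holds at $a$.**

### Locality implies equation (2)

**Proof of Theorem 1(b).** Suppose the algorithm uses $T$ rounds, where $0\le T\le(n/24)^{1/3}-4$. Set $L=\lfloor(n/24)^{1/3}\rfloor-1$. Then $T\le L-3$ and $|V|\le n$.

Pad the 27 graphs with isolated nodes so that each has $n$ nodes. Use the same identifiers in all of them, and order each node's ports by its neighbours' identifiers. Fix all private and shared random bits, identically for the 27 executions. Define $f_i(a)$ from the resulting outputs by (9).

Fix $i$ and the two coordinates of $a$ other than $a_i$. Define the *height* of a node $(e,k)$ as the minimum of $x_i$ on $e$. By (G1), adjacent nodes differ in height by at most 1. By (G2), a graph edge that depends on $a_i$ has both ends at height at most 1.

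The nodes in (9) have height $L-1$. Every node within distance $T$ of them has height at least 2, so none is incident to a graph edge that depends on $a_i$. Hence the outputs in (9) do not depend on $a_i$. By (G2), neither do the entries of $\ell_a$ in (9).

For $e\in E_i$, the basis of $W_e$ does not involve $a_i$. So $w_{e,k}$ is a linear function of $a_i$, and therefore so is $f_i(a)$. Since the elements of $H^\times$ sum to zero, (2) holds.

By Lemma 2, equation (1) fails for some $a$. Thus, for every choice of random bits, at least one of the 27 outputs is invalid. By averaging, the algorithm fails on some $G_a$ with probability at least $1/27$. ∎

## 6. A matching classical algorithm

We use the following network decomposition result of Coiteux-Roy et al. [7].

> For each fixed $\alpha$, a deterministic LOCAL algorithm running in $\tilde O(n^{1/\alpha})$ rounds partitions any graph into clusters of weak diameter $\tilde O(n^{1/\alpha})$. It colours the clusters with $\alpha$ colours so that adjacent clusters have different colours.

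Weak diameter is measured in the whole graph. Apply the result with $\alpha=3$ to the power graph $G^r$, where $r=2\rho+6$. We obtain $V=V_1\sqcup V_2\sqcup V_3$, where distinct clusters of one colour are at distance greater than $r$ in $G$.

Below, $U$ denotes a cluster in $V_1$ and $D$ a cluster in $V_2$. We write $N_t(\cdot)$ for the closed radius-$t$ neighbourhood.

The simulation in [2] samples one colour class and completes a second by brute force. To handle a third class, we add observables near $V_1$ that determine all the relevant parities in $V_2$. The main point is that these observables commute.

### The additional observables

For a family $\Lambda$ of tests, let $z(\Lambda)\in\mathbb F_2^V$ be its sum. Call $\Lambda$ *$D$-admissible* if $z(\Lambda)$ vanishes on $V_3\cap N_{\rho+4}(D)$. For such a family and for $t\in\{2,\rho+4\}$, define:

- $z_t$, the sum of the tests in $\Lambda$ that meet $N_t(D)$;
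- $w_t$, the restriction of $z_t$ to $D\cup N_1(V_1)$;
- the shell $\Sigma_t(D)=\{v:t\le\operatorname{dist}(v,D)\le t+\rho+1\}$.

The two shells are disjoint. Both avoid $V_2$ and $N_1(D)$.

The vector $z_t$ is even. It agrees with $z(\Lambda)$ on $N_t(D)$ and vanishes outside $N_{t+\rho}(D)$. So its support meets $V_2$ only in $D$, and meets $V_3$ only at distances from $t+1$ to $t+\rho$ from $D$.

The discarded part $z_t+w_t$ is supported in $V_3\setminus N_1(V_1)$, at those same distances. Since $Aw_t=A(z_t+w_t)$, the support of $Aw_t$ lies in $\Sigma_t(D)\cap V_3$. Each node in this support also has a neighbour in the support of $w_t$, and that neighbour is not in $D$. So the node lies in $N_2(V_1)$.

The sets $N_2(U)$ are disjoint. Hence, up to a phase,
$$g(w_t)=\mathsf X^{z(\Lambda)|_D}\ \mathsf X^{w_t|_{V_1}}\prod_UP_t(U,D,\Lambda), \tag{10}$$
where $P_t(U,D,\Lambda)$ is a Hermitian Pauli operator supported in $V_3\cap N_2(U)\cap\Sigma_t(D)$.

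**Lemma 4.** All the operators $P_2(U,D,\Lambda)$ commute.

*Proof.* Operators with different $U$ have disjoint supports. So do operators with different $D$, because $\Sigma_2(D)\subseteq N_{\rho+3}(D)$.

Fix $U,D$ and two $D$-admissible families $\Lambda,\Lambda'$, with associated vectors $w_t,w'_t$. The vector $\eta=w_2+w_{\rho+4}$ vanishes on $V_2$ and is supported in $N_1(V_1)$. Let $\eta_U$ be its restriction to $N_1(U)$.

Up to a phase, $g(\eta)$ is the product of the operators $g(\eta_{U'})$ over all clusters $U'$ in $V_1$. These have disjoint supports, contained in the sets $N_2(U')$. Comparing with (10) gives, up to a phase,
$$g(\eta_U)=\mathsf X^{\eta|_U}\,P_2(U,D,\Lambda)\,P_{\rho+4}(U,D,\Lambda).$$

The Pauli operators $g(\eta_U)$ and $g(w'_2)$ share the eigenvector $\Psi$, so they commute. On $V_1\cup V_2$, both use only $\mathsf X$. The factor $P_{\rho+4}(U,D,\Lambda)$ has support disjoint from that of $g(w'_2)$. The only factors that could anticommute are therefore $P_2(U,D,\Lambda)$ and $P_2(U,D,\Lambda')$, so they commute too. ∎

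### Proof of Theorem 1(c)

Consider the experiment that measures, on $\Psi$, every $\mathsf X_v$ with $v\in V_1\cup V_2$ and every $P_2(U,D,\Lambda)$. These observables commute by Lemma 4, since the latter are supported in $V_3$. Let $o_U$ collect the $\mathsf X$ outcomes on $U$ and the outcomes of all $P_2(U,\cdot,\cdot)$.

The state $\Psi$ is obtained from a product state by controlled-$\mathsf Z$ gates along edges. Conjugation by these gates enlarges the support of an operator by at most one step. Consequently, outcome probabilities can be computed from the graph near the measured set. Also, measurements on sets at pairwise distance at least 3 are mutually independent.

The classical algorithm has three steps.

1. Each $U$ chooses a value of $o_U$ that has positive probability. This fixes $y$ on $V_1$. By independence, the whole tuple $o=(o_U)_U$ has positive probability.
2. Each $D$ chooses a value of $y|_D$ that has positive probability conditional on $o$. By independence, this conditional law involves only the clusters $U$ within distance 4 of $D$.
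3. Each cluster in $V_3$ chooses its bits so that all tests meeting it are satisfied.

Admissibility and the operators for $D$ depend only on a constant-radius neighbourhood of $D$. Each step can therefore be carried out by brute force in $\tilde O(n^{1/3})$ rounds. It remains to show that step 3 is possible and that the output is valid.

Let $K$ be the span of the tests. Let $z=z(\Lambda)\in K$ be supported in $V_1\cup V_2$. Then $\Lambda$ is $D$-admissible for every $D$. By (4) and (10), $o$ determines the measured parity on $z|_D$, for each $D$.

Take an outcome of the whole experiment that has positive probability and extends $o$. Let $y^*$ be its bits on $V_1\cup V_2$. Then $y=y^*$ on $V_1$, and $y\cdot z|_D=y^*\cdot z|_D$ for each $D$. Hence
$$y\cdot z=y^*\cdot z=q(z).$$

So the linear functional $y$ on $\mathbb F_2^{V_1\cup V_2}$ and the linear functional $q$ on $K$ agree on the intersection of their domains. They have a common linear extension to $\mathbb F_2^V$. This extension is a valid output extending the choices in steps 1 and 2.

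No test meets two clusters of $V_3$. Those clusters can therefore choose their completions separately, and every test is satisfied. ∎

## 7. Consequences

**One round suffices for a variant.** In step 2 of the quantum algorithm, let each node apply its gates, then measure all the qubits it holds in the $\mathsf X$ basis and output the results. Let $y_v$ be the sum of the results for the qubits that $v$ created. An outcome has amplitude proportional to $\sum_\beta(-1)^{q(\beta)+\beta\cdot y}$, so $y$ has the same law as before.

Requiring this $y$ to solve Local Parity defines an LCL with a one-round exact quantum algorithm. It still needs $\Omega(n^{1/3})$ classical rounds, since $y$ can be computed from its outputs in one more round.

**On three-dimensional grids the gap is the largest possible.** Give each vertex $x$ of the oriented grid $\{0,\dots,L\}^3$ twenty-four virtual nodes. Its input label proposes edges to virtual nodes at $x+\{-1,0,1\}^3$, and an edge is present when both ends propose it. Solving Local Parity on the virtual graph is an LCL with an $O(1)$-round quantum algorithm.

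Encode $G_a$ by placing $(e,k)$ at the lower end of $e$. Changing $a_i$ changes input labels only where $x_i\le1$, so the proof in Section 5 excludes $L-3$ classical rounds. The classical complexity is thus of the order of the diameter.

**Qubits can help much more than randomness.** For LCLs, private randomness saves at most a polylogarithmic factor in rounds [10, 19]. By Theorem 1, quantum communication can save a polynomial factor.

**Quantum-LOCAL can be polynomially stronger than SLOCAL.** An algorithm of locality $t$ in the sequential SLOCAL model can be simulated in $t\cdot\operatorname{polylog}n$ classical rounds [11, 19]. Hence Local Parity needs SLOCAL locality $\tilde\Omega(n^{1/3})$.

**What remains open.** Together with [2], Theorem 1 shows that the supremum of the classical exponents of LCLs with constant-round quantum algorithms lies in $[1/3,1/2]$. We do not determine it. Section 6 applies to any constant bound on the size of the even sets, so enlarging the checks in Local Parity cannot raise the exponent.
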